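# Embedded constant mean curvature surfaces of every positive genus bounded by a circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** The embedded spherical cap conjecture asserts that a compact embedded surface in $\mathbb R^3$ with nonzero constant mean curvature, bounded by a round circle, is a spherical cap. We disprove it by constructing counterexamples of every genus $g\ge1$. The construction works in each space form of curvature $\kappa$ and for every mean curvature $H$ with $H^2+\kappa>0$. Both ranges are optimal. The surfaces bifurcate from branched covers of a round sphere whose branch points lie on the boundary.

## 1. Introduction

Let $\mathbb M^3(\kappa)$ be the simply connected space form of curvature $\kappa$. Its rotational surfaces of constant mean curvature (cmc) $H$ are known explicitly; Polly [17] gives parametrizations, organized by the sign of $H^2+\kappa$. A central global question is which hypotheses force a cmc surface to be rotational. For closed surfaces in $\mathbb R^3$, genus zero suffices (Hopf), and so does embeddedness (Alexandrov).

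Sa Earp, Brito, Meeks and Rosenberg [18] stated the two analogous conjectures for a compact surface in $\mathbb R^3$ with constant $H\neq0$, bounded by a round circle of radius $r$.

**Conjecture A.** *If the surface is an immersed disk, it is a spherical cap.*

**Conjecture B.** *If the surface is embedded, it is a spherical cap.*

Conjecture A goes back to a 1984 problem of Gulliver and Kusner. It was proved in 2026 by Espinar [6] and by Maximo and Nunes [13]. López [12] extended this result to $\mathbb S^3$ and $\mathbb H^3$.

Conjecture B has remained open; see [6, 10, 11]. It was known under each of the following additional hypotheses:

* the surface does not meet the plane of the circle outside the circle (Koiso [8]);
* the surface is transverse to that plane along its boundary [18];
* the surface lies in a closed ball of radius $1/|H|$ (Barbosa [2]);
* $|H|r=1$ (Brito and Sa Earp [3]).

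In the other direction, Kapouleas [7] constructed immersed examples of every genus $g\ge3$, but these have self-intersections.

We show that Conjecture B is false.

**Theorem 1.** *Let $H^2+\kappa>0$ and $g\ge1$. Then $\mathbb M^3(\kappa)$ contains infinitely many pairwise non-congruent compact, connected, orientable surfaces of genus $g$ which have constant mean curvature $H$, are smoothly embedded up to and including the boundary, and are bounded by a round circle.*

*They have a dihedral symmetry group of order $2(g+1)$, and can be taken in any neighbourhood of a geodesic sphere of mean curvature $H$. In $\mathbb R^3$ the radius of the circle satisfies $1-Cg^{-2}\le |H|r<1$, with an absolute constant $C$.*

In particular, even for embedded surfaces, the radius $1/|H|$ in Barbosa's theorem cannot be increased, and the hypothesis $|H|r=1$ cannot be weakened to $|H|r>1-\delta$. The radius $r$ is determined by the construction; we do not prescribe it.

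Theorem 1 also completes the list of triples $(\kappa,H,g)$ for which rigidity fails.

**Corollary 2.** *A compact, connected, orientable, embedded cmc $H$ surface of genus $g$ in $\mathbb M^3(\kappa)$, bounded by a circle and not totally umbilical, exists if and only if $g\ge1$ and $H^2+\kappa>0$.*

Indeed, cmc disks bounded by a circle are totally umbilical by [6, 12, 13]. So are compact cmc surfaces of any genus bounded by a circle when $H^2+\kappa\le0$. This follows from the maximum principle if $\kappa=0$, and is proved in [9] if $\kappa<0$. None of these results is used in the proof of Theorem 1.

### Outline

Cut a sphere along a circle $\Gamma$ into a small cap and a large cap. Divide $\Gamma$ into $2n$ arcs, and glue two copies of the small cap to the large cap along alternate arcs. The result has genus $n-1$, and its boundary covers $\Gamma$ once. It has two defects: the small caps coincide, and there are $2n$ boundary branch points of angle $3\pi$.

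For exactly one size of the small cap, this surface carries a symmetric Jacobi field vanishing on the boundary (Section 3). We bifurcate along it, solving the parametric cmc system without requiring conformality (Section 4). For suitable arc lengths, the Jacobi field pushes one small cap outward and the other inward (Section 5). Two conformal moduli are then enough to make the solution conformal (Section 6). Finally, conformality forces each branch point to open into an embedded piece modelled on half of Enneper's surface (Section 7).

The bifurcation step follows Crandall and Rabinowitz [5]. Obtaining conformality by varying the conformal structure is the classical strategy of Douglas and Courant [4]. Jacobi operators of branched covers of the sphere were studied by Montiel and Ros [14]. For the half Enneper surface as an embedded minimal surface bounded by a line, see White [19] and Pérez [16]. Apart from these ideas, we use only standard elliptic theory [1, 15].

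## 2. The equation and its branched solutions

### 2.1 The equation

After scaling and choosing the normal, we may assume $H^2+\kappa=1$ and $H\ge0$. We use the conformal model of $\mathbb M^3(\kappa)$ with metric
$$\lambda^2|dX|^2,\qquad \lambda(X)=\frac{2}{(1+H)+(1-H)|X|^2},$$
on the part of $\mathbb R^3$ where the denominator is positive. The group $O(3)$ acts by isometries, and the unit sphere $S^2$ has mean curvature $H$. The Euclidean case is $H=1$, $\lambda\equiv1$. Dot products, cross products and norms are always Euclidean, and $\mathbf e=(0,0,1)$.

For a map $X$ from a Riemann surface with local coordinate $\zeta=x+iy$, consider the conformally invariant equation
$$\mathcal H(X):=\Delta X-(1-H)\lambda\Big(2\sum_{i=x,y}(X\cdot X_i)X_i-|\nabla X|^2X\Big)+2H\lambda\,X_x\times X_y=0. \tag{1}$$
The first two terms are the tension field of $X$ for the metric $\lambda^2|dX|^2$. We need three facts.

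* A conformal immersion solving (1) has constant mean curvature $H$.
* For any solution the tension field is orthogonal to $X_x$ and $X_y$. Hence $\Phi=\lambda^2X_\zeta\cdot X_\zeta\,d\zeta^2$ is a holomorphic quadratic differential. The map $X$ is weakly conformal exactly when $\Phi=0$.
* Every holomorphic map $F$ into $S^2$, oriented by the outward normal, solves (1). Indeed, with $q=|\nabla F|^2$ we have $\Delta F=-qF$ and $2F_x\times F_y=qF$.

For $c\in(0,1)$ put $s_c=\operatorname{artanh}c$, and define $P_c:\widehat{\mathbb C}\to S^2\subset\mathbb C\times\mathbb R$ by
$$P_c(z)=\frac{(2e^{-s_c}z,\ 1-e^{-2s_c}|z|^2)}{1+e^{-2s_c}|z|^2}.$$
This biholomorphism maps $\{|z|=1\}$ to the circle $\Gamma_c=S^2\cap\{X\cdot \mathbf e=c\}$, and $\{|z|\le1\}$ to the small cap above $\Gamma_c$. Writing $z=e^{s+i\varphi}$, the round metric is
$$\omega^2(ds^2+d\varphi^2),\qquad \omega=\operatorname{sech}(s-s_c).$$

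### 2.2 A family of Riemann surfaces

Fix $n=g+1\ge2$ and put $\beta=\pi/n$. For $\tau=(a,b)\in(0,1)^2$ let
$$R_\tau(w)=\frac{(w-a)(w+b)}{w(1-aw)(1+bw)},\qquad 
M_\tau=\{(w,z)\in\mathbb C\times\widehat{\mathbb C}:\ |w|\le1,\ z^n=R_\tau(w)\}.$$
This is an $n$-fold cyclic cover of the closed disk. It is totally branched at three points $N_1,N_0,N_2$, lying over $w=-b,0,a$ respectively. At these points $z$ or $1/z$ is a local coordinate.

On the unit circle $|R_\tau|=1$, and $R_\tau$ has winding number one. Hence $\partial M_\tau$ is connected. Since $\chi(M_\tau)=n-3(n-1)$, the genus of $M_\tau$ is $n-1=g$.

The dihedral group $G$ of order $2n$ acts on $M_\tau$ by
$$(w,z)\mapsto(w,e^{2i\beta}z),\qquad (w,z)\mapsto(\bar w,\bar z).$$
It acts on $\mathbb R^3$ by the corresponding rotations and reflections fixing $\mathbf e$. The map
$$F=F_{\tau,c}=P_c\circ z:M_\tau\to S^2$$
is holomorphic and $G$-equivariant, and it sends $\partial M_\tau$ to $\Gamma_c$.

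The $M_\tau$ form a smooth bundle of $G$-surfaces over the square $(0,1)^2$. We trivialize it equivariantly and identify all $M_\tau$ with one $G$-surface $M$. The functions $w,z$ and the conformal structure then depend smoothly on $\tau$. We also choose $G$-invariant conformal metrics depending smoothly on $\tau$. These make $\Delta$, $q$, $\mathcal H$ and the normal derivative $\partial_\nu$ globally defined.

Near the boundary arc that starts at $(1,1)$ and covers the upper semicircle, we use the holomorphic coordinate
$$\eta=x+iy,\qquad w=e^{i\eta},\qquad y\ge0.$$
Put $\sigma=1-a^2-ab-b^2$. Direct calculation gives
$$\begin{aligned}
\frac{d}{dx}\arg R_\tau(e^{ix})&=\frac{1-a^2}{|1-ae^{ix}|^2}+\frac{1-b^2}{|1+be^{ix}|^2}-1\\
&=\frac{ab\,(2\cos x-a+b)^2+(1+ab)\,\sigma}{|1-ae^{ix}|^2\,|1+be^{ix}|^2}.
\end{aligned}\tag{2}$$

We parametrize the curve $\{\sigma=0\}$ as $\tau(t)$, for $0<t<\beta$, by
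$$a=\frac{\sin\vartheta}{\sqrt3}+\cos\vartheta,\qquad b=\frac{\sin\vartheta}{\sqrt3}-\cos\vartheta,\qquad \vartheta=\vartheta(t)=\frac{2\pi-nt}{3}.$$
Near this curve we use $(t,\sigma)$ as coordinates for $\tau$, where $t$ is defined by $a-b=2\cos\vartheta(t)$. We write $M_t=M_{\tau(t)}$, and set
$$I_1=\{\varphi:\operatorname{dist}(\varphi,2\beta\mathbb Z)<t\},\qquad I_2=\{\varphi:\operatorname{dist}(\varphi,2\beta\mathbb Z)>t\},$$
viewed as subsets of the unit circle.

**Lemma 3.** *The surface $M_t$ is the union of three $G$-invariant closed disks $U_1\ni N_1$, $U_2\ni N_2$ and $L\ni N_0$, with the following properties.*

1. *The function $z$ identifies each $U_i$ with $\{|z|\le1\}$, and $L$ with $\{|z|\ge1\}$.*
2. *The disk $U_i$ is glued to $L$ along $\overline{I_i}$, and the rest of $\partial U_i$ lies in $\partial M_t$.*
3. *The zeros of $dz$ are double. They form the $G$-orbit of the boundary point $o_t$ given by $\eta=\vartheta(t)$, at which $z=e^{it}$.*

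*Proof.* Write $R=R_{\tau(t)}$, $w_0=e^{i\vartheta}$ and $R_0=R(w_0)$. By (2), $R-R_0$ has a triple zero at $w_0$. Therefore
$$(w-a)(w+b)-R_0w(1-aw)(1+bw)=abR_0(w-w_0)^3.$$
Setting $w=0$ gives $R_0=w_0^{-3}=e^{int}$. Together with the conjugate identity, we get
$$\frac{R-R_0}{R-\bar R_0}=\frac{R_0}{\bar R_0}\Big(\frac{w-w_0}{w-\bar w_0}\Big)^3.$$
Thus $w_0$ and $\bar w_0$ are the only critical points of $R$. The set $\{|R|=1\}$ cuts the unit disk into three lunes of angle $\pi/3$, each mapped bijectively onto one side of the unit circle.

By (2), $\arg R$ increases along $|w|=1$. So the two outer lunes map onto $\{|R|\le1\}$ and contain $-b$ and $a$. The middle lune maps onto $\{|R|\ge1\}$ and contains $0$. The lune containing $a$ meets $|w|=1$ in the arc through $w=1$, which maps onto $\{|\arg R|\le nt\}$. The lune containing $-b$ meets $|w|=1$ in the complementary arc. Taking $n$-th roots proves the lemma. ∎

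We call the zeros of $dz$ the *branch points*.

## 3. Jacobi fields

In this paper a *Jacobi field* for $(\tau,c)$ means a $G$-invariant solution of
$$\Delta u+qu=0\ \text{ on }M,\qquad u=0\ \text{ on }\partial M,\qquad q=q_c=|\nabla F_{\tau,c}|^2.$$
Since $M$ and $q$ are smooth, Jacobi fields are smooth up to the boundary, including at the branch points.

**Proposition 4.** *For each $t\in(0,\beta)$ there is exactly one $c=c(t)\in(0,1)$ for which $(\tau(t),c)$ has a nonzero Jacobi field. For this value:*

1. *the Jacobi fields are the multiples of one function $u_t$, with $u_t(N_1)=1$ and $u_t(N_2)<0$;*
2. *$\int_M u_t^2\,\partial_cq\ne0$;*
3. *$c(t)\le C\sqrt{t/n}$ for $t\le\beta/2$, with an absolute constant $C$.*

*Proof.* **Reduction to the circle.** Let $\mathcal V$ be the space of pairs $\psi=(\psi_1,\psi_2)$ of real, even, $2\beta$-periodic $H^{1/2}$ functions on the circle, with $\psi_i=0$ almost everywhere outside $I_i$. Their Fourier coefficients $\hat\psi_i(k)$ vanish unless $k\in n\mathbb Z$. Put
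$$m_i=\hat\psi_i(0),\qquad \|\psi\|^2=\sum_k|k|\big(|\hat\psi_1(k)|^2+|\hat\psi_2(k)|^2\big).$$
Each $\psi_i$ vanishes on an interval, so this norm is equivalent to the $H^{1/2}$ norm on $\mathcal V$.

Use Lemma 3 and the conformal invariance of the Dirichlet integral. An invariant function in $H_0^1(M)$ is then the same as a triple of invariant $H^1$ functions on $U_1,U_2,L$ whose traces are $\psi_1,\psi_2,\psi_1+\psi_2$ for some $\psi\in\mathcal V$.

On each of the three disks the equation reads
$$u_{ss}+u_{\varphi\varphi}+2\operatorname{sech}^2(s-s_c)u=0.$$
For $k\ge0$, its solutions of frequency $k$ that are regular at $z=0$ and at $z=\infty$ are, respectively,
$$e^{ks}\big(k-\tanh(s-s_c)\big)e^{\pm ik\varphi},\qquad e^{-ks}\big(k+\tanh(s-s_c)\big)e^{\pm ik\varphi}.$$
Their amplitudes at $s=0$ are $k+c$ and $k-c$, which are nonzero. Hence the Dirichlet problem on each disk is uniquely solvable. The Dirichlet-to-Neumann eigenvalues are
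$$k-\frac{1-c^2}{k+c}\ \text{ on }U_i,\qquad k-\frac{1-c^2}{k-c}\ \text{ on }L. \tag{3}$$

For $\psi\in\mathcal V$, let $u^{c}_\psi\in H_0^1(M)$ be the function that solves the equation on each disk and has the traces above. Only frequency zero contributes at $N_i$, so
$$u^c_\psi(N_i)=m_i/c\qquad(i=1,2). \tag{4}$$

Let $Q_c(u)=\int_M(|\nabla u|^2-q_cu^2)$. By (3),
$$Q_c(u^c_\psi)=2\pi\,\frac{1-c^2}{c}\,B_c(\psi),\qquad B_c(\psi)=A_c(\psi)+2m_1m_2, \tag{5}$$
where
$$A_c(\psi)=\sum_{k\ne0}\Big(\mu^+_{|k|}\big(|\hat\psi_1(k)|^2+|\hat\psi_2(k)|^2\big)+\mu^-_{|k|}\,|\hat\psi_1(k)+\hat\psi_2(k)|^2\Big),$$
$$\mu_k^\pm=\frac{ck}{1-c^2}-\frac{c}{k\pm c}.$$
The term $2m_1m_2=(m_1+m_2)^2-m_1^2-m_2^2$ in (5) comes from frequency zero.

The function $u^c_\psi$ is $Q_c$-orthogonal to all functions whose three traces vanish. Therefore the Jacobi fields are exactly the $u^c_\psi$ with $\psi$ in the kernel of the bilinear form $B_c$.

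Only frequencies $|k|\ge2$ occur in $A_c$. For $k\ge2$ we have $k\pm c>1$, and so
$$\frac{ck}{2(1-c^2)}\le\mu_k^\pm\le\frac{ck}{1-c^2},\qquad 
\partial_c\mu^\pm_k=\frac{k(1+c^2)}{(1-c^2)^2}-\frac{k}{(k\pm c)^2}>0.$$
Consequently, for $\psi\neq0$,
$$\frac{c}{2(1-c^2)}\|\psi\|^2\le A_c(\psi)\le\frac{3c}{1-c^2}\|\psi\|^2,\qquad \partial_cA_c(\psi)>0. \tag{6}$$

**Existence, uniqueness and (1).** Define
$$\Theta(c)=\max_{\psi\ne0}\frac{-2m_1m_2}{A_c(\psi)}.$$
The maximum is positive, and it is attained because the numerator is weakly continuous. The function $\Theta$ is continuous. By (6), it decreases strictly from $+\infty$ to $0$ on $(0,1)$. Let $c(t)$ be the unique solution of $\Theta(c)=1$. Then $B_{c(t)}\ge0$, and a maximizer lies in its kernel.

Conversely, suppose that $\psi\neq0$ lies in the kernel of $B_c$ for some $c\in(0,1)$. Then $2m_1m_2=-A_c(\psi)<0$, so
$$\mathcal V=\mathbb R\psi\oplus\{m_1=0\}.$$
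On the second summand $B_c=A_c$ is positive definite. Hence $B_c\ge0$ and its kernel is $\mathbb R\psi$. It follows that $\Theta(c)=1$, that is, $c=c(t)$. Together with (4), this proves (1).

**Proof of (2).** Write $c_0=c(t)$ and $u_t=u^{c_0}_\psi$. The difference $u^c_\psi-u_t$ has vanishing traces. Therefore
$$Q_c(u^c_\psi)-Q_{c_0}(u_t)=Q_c(u^c_\psi,u_t)-Q_{c_0}(u^c_\psi,u_t)=-\int_M(q_c-q_{c_0})\,u^c_\psi\,u_t.$$
Divide by $c-c_0$ and let $c\to c_0$. Since $B_{c_0}(\psi)=0$, formulas (5) and (6) give
$$-\int_Mu_t^2\,\partial_cq=2\pi\,\frac{1-c_0^2}{c_0}\,\partial_cA_c(\psi)\Big|_{c=c_0}>0.$$

**Proof of (3).** Apply the embedding $H^{1/2}\subset L^4$ in the variable $n\varphi$. It gives
$$\|\psi_i-m_i\|_{L^4}\le Cn^{-1/2}\|\psi\|.$$
Since $\psi_2$ vanishes on $I_1$, which has length $2nt$, we get
$$|m_2|\le C(nt)^{-1/4}n^{-1/2}\|\psi\|.$$
Since $\psi_1$ vanishes on $I_2$, which has length at least $\pi$, we get $\|\psi_1\|_{L^4}\le Cn^{-1/2}\|\psi\|$. Hölder's inequality on $I_1$ then gives
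$$|m_1|\le C(nt)^{3/4}n^{-1/2}\|\psi\|.$$
Thus $|m_1m_2|\le C\sqrt{t/n}\,\|\psi\|^2$. Now (3) follows from $\Theta(c(t))=1$ and (6). ∎

## 4. Bifurcation with prescribed conformal structure

We solve (1) with the boundary conditions
$$|X|=1,\qquad X\cdot\mathbf e=c,\qquad \partial_\nu X\cdot(\mathbf e\times X)=0\qquad\text{on }\partial M. \tag{7}$$
They say that $X(\partial M)\subset\Gamma_c$ and that $\partial_\nu X$ is orthogonal to $\Gamma_c$.

Fix $\gamma\in(0,1)$, and let $\mathcal X$ be the space of $G$-equivariant maps in $C^{4,\gamma}(M,\mathbb R^3)$. For $X\in\mathcal X$ with values near $S^2$, define
$$\mathcal F(\tau,c,X)=\Big(\mathcal H(X),\ \tfrac12(|X|^2-1)\big|_{\partial M},\ (X\cdot \mathbf e-c)\big|_{\partial M},\ \partial_\nu X\cdot(\mathbf e\times X)\big|_{\partial M}\Big).$$
The target is the subspace of $C^{2,\gamma}\times C^{4,\gamma}\times C^{4,\gamma}\times C^{3,\gamma}$ with the corresponding symmetries. The first entry is equivariant and the next two are invariant. The last is invariant under rotations and odd under reflections.

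The map $\mathcal F$ is smooth, and $\mathcal F(\tau,c,F_{\tau,c})=0$ for all $(\tau,c)$. Let $\mathcal L=\mathcal L_{\tau,c}$ be its derivative in $X$ at $F=F_{\tau,c}$.

**Lemma 5.** *The operator $\mathcal L$ is Fredholm of index zero, and its kernel is $\{uF: u\text{ a Jacobi field}\}$. If $u=0$ on $\partial M$, then*
$$\mathcal L(uF)=\big((\Delta u+qu)F,0,0,0\big).$$
*If $(\phi F,0,0,0)$ lies in the range of $\mathcal L$, then $\int_M\phi u=0$ for every Jacobi field $u$.*

*Proof.* Write a variation as $Y=uF+Z$ with $Z\perp F$. Let $D$ be the pull-back connection on $F^*TS^2$ and $\Delta^D$ its Laplacian. Let $J=F\times{}$ be the complex structure of this bundle, so that $F_y=JF_x$. Put $p=\sum_iD_iZ\cdot F_i$.

The variation of $\lambda$ is $-(1-H)u$. The variations of the three terms of (1) are
$$(\Delta u-qu-2p)F+2\sum u_iF_i+\Delta^DZ-\tfrac q2Z,$$
$$(1-H)\Big[\big((2+H)qu+2p\big)F-2\sum u_iF_i+qZ\Big],$$
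$$H\Big[\big((1+H)qu+2p\big)F-2\sum u_iF_i+qZ\Big].$$

Let $T=\mathbf e\times F$. Then $JT$ is the tangential part of $\mathbf e$. The tangential part of $\mathbf e\times Z$ is $(F\cdot\mathbf e)JZ$, and $D_iT=(F\cdot \mathbf e)JF_i$. Adding the three terms and linearizing (7), we obtain
$$\mathcal LY=\Big((\Delta u+qu)F+\Delta^DZ+\tfrac q2Z,\ \ u,\ \ cu+Z\cdot JT,\ \ D_\nu Z\cdot T+c\,\partial_\nu F\cdot JZ\Big). \tag{8}$$

This operator is triangular, and its $u$-block is the Dirichlet problem for $\Delta+q$. All the assertions follow once we show that the $Z$-block is invertible.

The $Z$-block is a compact perturbation of
$$Z\mapsto(\Delta^DZ-Z,\ Z\cdot JT,\ D_\nu Z\cdot T).$$
Since $T\ne0$ on $\partial M$, this imposes a Dirichlet condition on one component and the natural condition on the other. It is invertible by the Lax–Milgram theorem and Schauder theory, and it commutes with $G$. So the $Z$-block has index zero, and it suffices to prove injectivity.

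Let $Z$ lie in its kernel, and put $W=D_xZ+JD_yZ$. The curvature of $D$ is $[D_x,D_y]=-\frac q2J$. Hence
$$(D_x-JD_y)W=\Delta^DZ+\tfrac q2Z=0,$$
and therefore
$$|W|^2=\partial_x(Z\cdot W)+\partial_y(JZ\cdot W). \tag{9}$$
This divergence identity is independent of the conformal coordinate.

Take a coordinate in which the boundary is $y=0$. Differentiating $Z\cdot JT=0$ along the boundary gives
$$D_xZ\cdot JT-c\,Z\cdot F_x=0.$$
The last boundary condition in (8) reads
$$D_yZ\cdot T+c\,Z\cdot F_x=0.$$
Their sum is $W\cdot JT=0$. Since $Z$ is parallel to $T$ on $\partial M$, we get $JZ\cdot W=0$ there. Integrating (9) gives $W=0$.

Thus $Z$ is a holomorphic section of $F^*TS^2$. So is $T$, whose only zeros are simple zeros at $N_0,N_1,N_2$. By rotational equivariance, $Z$ also vanishes at these points. The quotient $Z/T$ is therefore holomorphic on $M$ and real on $\partial M$, so it is a real constant. Under reflections $Z$ is equivariant and $T$ is anti-equivariant. Hence the constant is zero. ∎

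**Proposition 6.** *The pair $(c(t),u_t)$ depends smoothly on $t$. Let $[t_-,t_+]\subset(0,\beta)$. On a neighbourhood of $\{(\tau(t),0):t\in[t_-,t_+]\}$ there are smooth maps*
$$(\tau,\varepsilon)\mapsto c(\tau,\varepsilon)\in(0,1),\qquad (\tau,\varepsilon)\mapsto Y(\tau,\varepsilon)\in\mathcal X,$$
*such that*
$$X_{\tau,\varepsilon}=F_{\tau,c(\tau,\varepsilon)}+\varepsilon Y(\tau,\varepsilon)$$
*solves (1) and (7) with $c=c(\tau,\varepsilon)$. Moreover, $c(\tau(t),0)=c(t)$ and $Y(\tau(t),0)=u_tF$.*

*Proof.* For $Y$ in the affine hyperplane $\{Y(N_1)\cdot\mathbf e=1\}$ of $\mathcal X$, put
$$\mathcal G(\tau,\varepsilon,c,Y)=\int_0^1D_X\mathcal F(\tau,c,F_{\tau,c}+\theta\varepsilon Y)\,Y\,d\theta.$$
This smooth map equals $\varepsilon^{-1}\mathcal F(\tau,c,F_{\tau,c}+\varepsilon Y)$ for $\varepsilon\ne0$, and $\mathcal L_{\tau,c}Y$ for $\varepsilon=0$. It vanishes at $(\tau(t),0,c(t),u_tF)$. Its derivative there in $(c,Y)$ is
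$$(\dot c,\dot Y)\mapsto\mathcal L\dot Y+\dot c\,(\partial_c\mathcal L)(u_tF),\qquad \dot Y(N_1)\cdot\mathbf e=0. \tag{10}$$

By Lemma 5 and Proposition 4(1), $\mathcal L$ maps $\{\dot Y(N_1)\cdot\mathbf e=0\}$ isomorphically onto the range of $\mathcal L$, which has codimension one.

Now differentiate in $c$ the identity
$$\mathcal L_{\tau,c}(u_tF_{\tau,c})=\big((\Delta u_t+q_cu_t)F_{\tau,c},0,0,0\big).$$
This shows that $(\partial_c\mathcal L)(u_tF)$ equals $(u_t\,\partial_cq\,F,0,0,0)$ modulo the range of $\mathcal L$. By Lemma 5 and Proposition 4(2), this vector is not in the range. So (10) is an isomorphism.

The implicit function theorem gives a locally unique smooth solution near each $(\tau(t),0)$. At a nearby point $(\tau(t'),0)$, this solution is a normalized kernel element. By the uniqueness in Proposition 4 it equals $(c(t'),u_{t'}F)$. This proves smoothness in $t$. By compactness and local uniqueness, the local solutions fit together on a neighbourhood of the given arc. ∎

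## 5. The Jacobi field at the branch points

Using the coordinate $\eta=x+iy$, define the smooth function
$$d(t)=\partial_yu_t(o_t).$$
Since $u_t$ vanishes on $\partial M$, we have $d(t)=0$ exactly when $\nabla u_t$ vanishes at the branch points.

**Lemma 7.** *We have $c(\beta-t)=c(t)$. Moreover, there are $t_-<t_+$ in $(0,\beta)$ with $d(t_-)\,d(t_+)<0$.*

*Proof.* Replacing $t$ by $\beta-t$ interchanges $a$ and $b$. The map
$$\iota(w,z)=(-\bar w,e^{i\beta}\bar z)$$
is an anticonformal diffeomorphism from $M_t$ to $M_{\beta-t}$. It normalizes $G$, preserves $q_c$ and the coordinate $y$, exchanges $N_1$ and $N_2$, and sends $o_t$ to $o_{\beta-t}$. By Proposition 4,
$$c(\beta-t)=c(t),\qquad u_{\beta-t}\circ\iota=\frac{u_t}{u_t(N_2)},\qquad d(\beta-t)=\frac{d(t)}{u_t(N_2)}.$$
Since $u_t(N_2)<0$, it suffices to show that $d$ is not identically zero.

We claim that $d(t)=0$ implies $c'(t)=0$. Away from the branch points, let $\dot u$ be the $t$-derivative of $u_t$ with the local coordinate $z$ (or $1/z$) held fixed. Explicitly,
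$$\dot u=\partial_tu_t-du_t(\Xi),\qquad\text{where}\quad dz(\Xi)=\partial_tz.$$
The boundary is given by $|z|=1$ for every $t$, so $\dot u=0$ on $\partial M$ away from the branch points. Also,
$$\Delta\dot u+q\dot u=-c'(t)\,u_t\,\partial_cq.$$

Let $\varrho$ denote the distance to a branch point in a smooth coordinate on $M$. Since $dz$ has a double zero there, $\Xi=O(\varrho^{-2})$ and $\nabla\Xi=O(\varrho^{-3})$. If $d(t)=0$, then
$$u_t=O(\varrho^2),\qquad \nabla u_t=O(\varrho),\qquad \dot u=O(\varrho^{-1}),\qquad \nabla\dot u=O(\varrho^{-2}).$$
Apply Green's identity to $u_t$ and $\dot u$ outside half-disks of radius $\varrho$ around the branch points. The boundary terms are $O(\varrho)$. Letting $\varrho\to0$ gives $c'(t)\int_M u_t^2\,\partial_cq=0$. The claim follows from Proposition 4(2).

By Proposition 4(3), the positive function $c(t)$ tends to $0$ as $t\to0$. It is therefore not constant, so $d\not\equiv0$. ∎

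**Lemma 8.** *Suppose $d(t)=0$. Write $u=u_t$, $F=F_{\tau(t),c(t)}$ and $\zeta=\eta-\vartheta(t)$. Then:*

1. *$u=\alpha\operatorname{Im}\zeta^2+O(|\zeta|^3)$ with $\alpha>0$;*
2. *the map $(F,u):M\to S^2\times\mathbb R$ is injective.*

*Proof.* At $o_t$ we have $u=0$, $\nabla u=0$, $u_{xx}=0$ and $\Delta u=0$. So the expansion in (1) holds for some $\alpha\in\mathbb R$.

Let $\Pi$ be the union of the closed sectors $\{0\le\varphi\le\beta\}$ of $U_1$, $U_2$ and $L$. Its interior is connected. Its boundary consists of meridian arcs fixed by reflections in $G$, and one arc of $\partial M$. The only branch point in $\Pi$ is $o_t$.

The function $K=-\partial_\varphi u$ solves $\Delta K+qK=0$ away from the branch points. It vanishes on $\partial\Pi\setminus\{o_t\}$, by reflection symmetry and the Dirichlet condition.

By (2), the holomorphic function $f_0=-i\log z=\varphi-is$ satisfies
$$f_0'=\rho\zeta^2+O(|\zeta|^3),\qquad\rho>0. \tag{11}$$
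Hence, near $o_t$,
$$K=-2\operatorname{Re}\frac{u_\zeta}{f_0'}=\frac{2\alpha}{\rho}\,\frac{\operatorname{Im}\zeta}{|\zeta|^2}+O(1). \tag{12}$$

We compare $K$ with
$$\ell=F\cdot\big(\cos\tfrac\beta2,\ \sin\tfrac\beta2,\ 0\big),$$
which also solves $\Delta\ell+q\ell=0$. Since $\beta\le\pi/2$, the function $\ell$ is positive on $\Pi\setminus\{N_0,N_1,N_2\}$. Near $N_i$ it is comparable in $\Pi$ to the distance from $N_i$. Rotational symmetry gives $\nabla u(N_i)=0$, so $K$ vanishes to second order at $N_i$. Thus $\widehat K=K/\ell$ is continuous on $\Pi\setminus\{o_t\}$, vanishes on $\partial\Pi\setminus\{o_t\}$, and solves
$$\operatorname{div}(\ell^2\nabla\widehat K)=0$$
in the interior.

Suppose $\alpha\ge0$. By (12), $\widehat K$ is bounded below. For $\delta>0$, the function $k_\delta=(-\widehat K-\delta)^+$ is bounded, and its support meets $\partial\Pi$ at most at $o_t$. If $\chi$ is a cutoff vanishing near $o_t$, testing the equation with $\chi^2k_\delta$ gives
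$$\int_\Pi\ell^2\chi^2|\nabla k_\delta|^2\le4\int_\Pi\ell^2k_\delta^2|\nabla\chi|^2.$$
Logarithmic cutoffs tending to $1$ make the right side tend to zero. So $k_\delta=0$ for every $\delta$, and $K\ge0$. The same argument shows that $\alpha\le0$ implies $K\le0$.

Let $\psi_L=\psi_1+\psi_2$ be the trace of $u$ on $\partial L$. It is continuous, $\psi_L(t)=0$, and $\psi_L'=-K$ on $(0,t)\cup(t,\beta)$. If $\alpha\le0$, then $\psi_L\le0$ on $[0,t]$, so $m_1\le0$. This contradicts (4), because $u(N_1)=1$. Hence $\alpha>0$, which proves (1).

By the strong maximum principle, $K>0$ in the interior of $\Pi$. It follows that
$$\psi_1>0\ \text{ on }I_1,\qquad \psi_2<0\ \text{ on }I_2.$$
On $U_1$ and $U_2$ the equation has the positive solution $F\cdot\mathbf e\ge c$, so the maximum principle applies there. It gives $u>0$ in the interior of $U_1$ and $u<0$ in the interior of $U_2$.

By Lemma 3, every fibre of $F$ with more than one point has exactly two points, and is of one of the following types:

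* an interior point of $U_1$, where $u>0$, and an interior point of $U_2$, where $u<0$;
* a point of a gluing arc over $I_i$, where $u=\psi_i\ne0$, and a point of $\partial M$, where $u=0$.

In both cases $u$ separates the two points. This proves (2). ∎

## 6. Making the solutions conformal

Fix $t_\pm$ as in Lemma 7, and let $X=X_{\tau,\varepsilon}$ be the solutions of Proposition 6. On $M$ define
$$h=\log|X|=\varepsilon v.$$
Since $|F|=1$, the function $v\in C^{4,\gamma}(M)$ depends smoothly on $(\tau,\varepsilon)$, including at $\varepsilon=0$. At $(\tau(t),0)$ it equals $u_t$.

Near the boundary we can write locally
$$X=e^hP_c(e^{if}),$$
where $f$ is complex-valued and equals $-i\log z$ when $\varepsilon=0$. In the coordinates $(h,f)$ the Euclidean metric is $e^{2h}(dh^2+\omega^2|df|^2)$. Therefore
$$\Phi=\lambda^2e^{2h}\big(h_\eta^2+\omega^2f_\eta\,\overline{f_{\bar\eta}}\big)\,d\eta^2. \tag{13}$$
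The boundary conditions (7) become
$$h=0,\qquad \operatorname{Im}f=0,\qquad \partial_y\operatorname{Re}f=0\qquad\text{on }y=0. \tag{14}$$
In these coordinates (1) is a semilinear Laplace system with Dirichlet and Neumann conditions. Schauder estimates show that $X$ is $C^\infty$ up to the boundary. Also, by (14), $f_\eta$ is real on $y=0$.

**Proposition 9.** *For every sufficiently small $\varepsilon>0$ there are $t_\varepsilon\in[t_-,t_+]$, a parameter $\tau_\varepsilon=\tau(t_\varepsilon)+O(\varepsilon)$, and a real number $x_\varepsilon=\vartheta(t_\varepsilon)+O(\varepsilon)$, with the following properties. The map $X_{\tau_\varepsilon,\varepsilon}$ is weakly conformal, and*
$$f_\eta=0,\qquad\partial_xf_\eta=0,\qquad\nabla v=0\qquad\text{at }\eta=x_\varepsilon. \tag{15}$$

*Proof.* Let $E(x,\sigma,t,\varepsilon)\in\mathbb R$ be the value of $f_\eta$ at the boundary point $\eta=x$, for the parameter $\tau$ with coordinates $(t,\sigma)$. This is a $C^3$ function. For $\varepsilon=0$ it is $1/n$ times the expression (2). Hence, at $(x,\sigma,t,\varepsilon)=(\vartheta(t),0,t,0)$,
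$$E=E_x=0,\qquad E_\sigma>0,\qquad E_{xx}>0.$$
The Jacobian of $(E,E_x)$ with respect to $(x,\sigma)$ is $-E_\sigma E_{xx}\ne0$. So the system $E=E_x=0$ has a $C^1$ solution
$$x(t,\varepsilon)=\vartheta(t)+O(\varepsilon),\qquad \sigma(t,\varepsilon)=O(\varepsilon),$$
defined for $t\in[t_-,t_+]$ and small $\varepsilon$.

For these parameters, let $d(t,\varepsilon)$ be the value of $\partial_yv$ at $\eta=x(t,\varepsilon)$. This function is continuous, and $d(t,0)=d(t)$. By Lemma 7 and the intermediate value theorem, for each small $\varepsilon$ there is $t_\varepsilon$ with $d(t_\varepsilon,\varepsilon)=0$. Let $x_\varepsilon$ and $\tau_\varepsilon$ be the corresponding point and parameter. Since $v=0$ on the boundary, (15) holds.

It remains to show that $\Phi=0$. By (7), $X_x\cdot X_y=0$ on the boundary, so $\Phi$ is real along $\partial M$. It is invariant under the rotations in $G$, so it descends to a meromorphic quadratic differential on the disk $|w|\le1$.

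The descended differential has at most simple poles, located at $-b,0,a$. To see this, choose a coordinate $\xi$ at $N_i$ with $\xi^n=w-w(N_i)$. An invariant holomorphic quadratic differential is a series in the terms
$$\xi^{jn-2}d\xi^2=n^{-2}\big(w-w(N_i)\big)^{j-2}dw^2,\qquad j\ge1.$$

By Schwarz reflection, the differential extends to $\widehat{\mathbb C}$ with at most six simple poles. A nonzero meromorphic quadratic differential on $\widehat{\mathbb C}$ has four more poles than zeros. So, unless $\Phi=0$, the extension has at most two zeros, counted with multiplicity.

On the other hand, (13) and (15) show that $\Phi=O(|x-x_\varepsilon|^2)$ along the boundary. The extension therefore has a zero of order at least two at $w=e^{ix_\varepsilon}$. By reflection symmetry it has another at the distinct point $e^{-ix_\varepsilon}$. This gives at least four zeros, so $\Phi=0$. ∎

## 7. Embeddedness

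Choose $\varepsilon_j\downarrow0$ such that $t_{\varepsilon_j}\to t_*\in[t_-,t_+]$. Denote the corresponding maps by $X_j$, $f_j$ and $v_j$. Then
$$X_j\to F:=F_{\tau(t_*),c(t_*)},\qquad v_j\to u:=u_{t_*}\qquad\text{in }C^4(M). \tag{16}$$
Passing to the limit in (15) gives $d(t_*)=0$. So Lemma 8 applies to $F$ and $u$.

**Lemma 10.** *There is a neighbourhood of $o_{t_*}$ in $M$ on which $X_j$ is an injective immersion for all large $j$.*

*Proof.* For $X_j$ we use the coordinate $\zeta=\eta-x_{\varepsilon_j}$, and we now write $\zeta=x+iy$. Put $B_r^+=\{|\zeta|\le r,\ y\ge0\}$. On a fixed half-disk, $f_j$ and $v_j$ converge in $C^4$ to $f_0$ and $u$. By (11) and Lemma 8,
$$f_0'=\rho\zeta^2+O(|\zeta|^3),\qquad u=2\alpha xy+O(|\zeta|^3),\qquad \rho,\alpha>0.$$
We drop the index $j$ from now on. By (13), conformality reads
$$\omega^2f_\zeta\,\overline{f_{\bar\zeta}}=-\varepsilon^2v_\zeta^2. \tag{17}$$

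**Step 1: $f_\zeta$ vanishes to second order at $0$.** Apply $\partial_{\bar\zeta}$ to (17) at $0$. By (15) we get
$$f_{\zeta\bar\zeta}(0)\,\overline{f_{\bar\zeta}(0)}=0.$$
If $f_{\bar\zeta}(0)=0$, then $dX(0)=0$. In that case (1) gives $\Delta X(0)=0$, and hence $\Delta f(0)=0$. So $f_{\zeta\bar\zeta}(0)=0$ in either case. Since $\partial_xf_\zeta(0)=0$, also $f_{\zeta\zeta}(0)=0$.

**Step 2: uniform estimates.** Define
$$V=\frac{v_y-iv_x}{2\alpha},\qquad \Psi=\frac{v}{2\alpha y}+iy.$$
Viewed as a vector field, $V$ is tangent to the level sets of $v$. The map $\Psi$ extends smoothly to $y=0$, because $v$ vanishes there. By (15), $V(0)=\Psi(0)=0$.

As $j\to\infty$, the maps $V$ and $\Psi$ converge in $C^1$ to maps of the form $\bar\zeta+O(|\zeta|^2)$ and $\zeta+O(|\zeta|^2)$. Fix a small absolute constant $\delta>0$. By Taylor's theorem and Step 1, there is $r>0$ such that, for all large $j$,
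$$|f_\zeta-\rho\zeta^2|\le\delta\rho|\zeta|^2,\qquad|V-\bar\zeta|\le\delta|\zeta|,\qquad|d\Psi-\mathrm{Id}|\le\delta\qquad\text{on }B^+_{2r}. \tag{18}$$
Since $v_\zeta=-i\alpha\overline V$, equation (17) gives
$$f_{\bar\zeta}=\frac{\varepsilon^2\alpha^2V^2}{\omega^2\,\overline{f_\zeta}}\qquad(\zeta\ne0). \tag{19}$$

**Step 3: immersion.** By (18) and (19), $|f_{\bar\zeta}|$ is bounded below by a positive multiple of $\varepsilon^2$ on $B^+_{2r}\setminus\{0\}$. By continuity the same bound holds at $0$. So $dX\ne0$ on $B^+_{2r}$. Since $X$ is weakly conformal, it is an immersion there.

**Step 4: injectivity.** By (18), $\Psi$ is a diffeomorphism onto its image. It preserves $y$ and satisfies $|\Psi-\zeta|\le\delta|\zeta|$. Its image therefore contains $B_r^+$, and $\Omega=\Psi^{-1}(B_r^+)$ contains $B^+_{r/2}$.

Since $(h,f)$ are local coordinates in space and $h=\varepsilon v$, it suffices to show that $f$ is injective on each level set of $v$ in $\Omega$. These level sets are explicit, because
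$$v=2\alpha\operatorname{Re}\Psi\operatorname{Im}\Psi.$$

For $\zeta\ne0$, formula (19) gives
$$df(V)=f_\zeta V+f_{\bar\zeta}\overline V=f_\zeta V\Big(1+\frac{\varepsilon^2\alpha^2|V|^2}{\omega^2|f_\zeta|^2}\Big).$$
The last factor is real and positive. By (18),
$$f_\zeta V=\rho|\zeta|^2\zeta\,(1+O(\delta)),\qquad \Psi=\zeta\,(1+O(\delta)).$$
For small $\delta$ we conclude that
$$df(V)\ne0,\quad\text{and the angle between }df(V)\text{ and }\Psi\text{ is less than }\pi/8. \tag{20}$$

A nonempty positive level set of $v$ in $\Omega$ is mapped by $\Psi$ onto a connected piece of a hyperbola in the first quadrant. By (20), $\operatorname{Re}(e^{-i\pi/4}f)$ is strictly monotone along it. A nonempty negative level set is mapped onto a connected piece of a hyperbola in the second quadrant, and $\operatorname{Re}(e^{-3i\pi/4}f)$ is strictly monotone along it.

The zero level set consists of the origin and three arcs. These are mapped by $\Psi$ to the segments from $0$ in the directions $1,-1,i$. Since $d\Psi(V)=\overline\Psi\,(1+O(\delta))$, the field $V$ points away from the origin on the first two arcs and towards it on the third.

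Traverse the three arcs away from the origin. By (20), the derivative of $f$ lies within angle $\pi/8$ of $1$, $-1$ and $-i$, respectively. So $f-f(0)$ maps the arcs injectively into three disjoint open cones with vertex $0$. Hence $f$ is injective on the zero level set too. ∎

**Remark.** The same computation identifies the local model. Put $\zeta=\varepsilon\xi$ and divide $(f-f(0),h)$ by $\varepsilon^3$. The limit is
$$\Big(\frac\rho3\,\xi^3+\frac{\alpha^2}{\rho\,(1-c(t_*)^2)}\,\bar\xi,\ \ \alpha\operatorname{Im}\xi^2\Big),\qquad\operatorname{Im}\xi\ge0.$$
In the limiting flat metric this is half of Enneper's surface.

### Proof of Theorem 1

The branch points of $F$ form one $G$-orbit. By Lemma 10 and equivariance, each has a neighbourhood on which $X_j$ is an injective immersion for all large $j$. Every other point of $M$ also has such a neighbourhood, because $F$ is an immersion there and $X_j\to F$ in $C^1$. By compactness, $X_j$ is an immersion for large $j$.

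Suppose that $X_j$ fails to be injective for infinitely many $j$. Along a subsequence there are points $p_j\ne p_j'$ with
$$X_j(p_j)=X_j(p_j'),\qquad p_j\to p,\qquad p_j'\to p'.$$
Since $v_j=\varepsilon_j^{-1}\log|X_j|$, we also have $v_j(p_j)=v_j(p_j')$. By (16), $F(p)=F(p')$ and $u(p)=u(p')$. Lemma 8(2) gives $p=p'$. This contradicts the injectivity of $X_j$ on a fixed neighbourhood of $p$.

Hence, for large $j$, the map $X_j$ is a smooth conformal embedding of $M$ that solves (1). Its image is a compact, connected, orientable, $G$-invariant surface of genus $g$ with constant mean curvature $H$. Its boundary is an embedded closed curve contained in the circle $\Gamma_{c_j}$, where $c_j=c(\tau_{\varepsilon_j},\varepsilon_j)$. So the boundary is that circle. By (16), the surfaces eventually lie in any given neighbourhood of $S^2$.

To see that infinitely many of them are non-congruent, consider the supremum of the ratio of intrinsic to ambient distance. This is a finite congruence invariant of a compact, connected, smoothly embedded surface. The intrinsic distance between $X_j(N_1)$ and $X_j(N_2)$ is bounded below, because $F$ is an immersion near $N_1$. Both points converge to $\mathbf e$. So the invariant tends to infinity.

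Finally, in $\mathbb R^3$ with $H=1$, the boundary radius is $\sqrt{1-c_j^2}$, and $c_j\to c(t_*)$. Proposition 4(3) and the identity $c(\beta-t)=c(t)$ give $c(t_*)\le C/n$. Hence $1-Cg^{-2}\le|H|r<1$ for large $j$, after enlarging $C$. ∎
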